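\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{{\sc #1.} }{\hfill $\Box$\medskip}

\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\bo}{\bar\omega}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{On the Plateau problem for Brownian motion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A Brownian path in $\R^d$, $d\ge3$, closed by its chord, bounds no surface of
finite area. We prove that a) it nevertheless bounds an area minimizing
current, which in $\R^3$ is a smooth embedded minimal surface away from the
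path; b) the least area spanned by the inscribed polygon with $2^m$ steps is
$\kappa_d m+O(1)$, and in $\R^3$ the remainder converges to a nontrivial random
variable, the renormalized area of the path.
\end{abstract}

\section{Introduction}

Two older problems lie behind this paper. Flandoli, Giaquinta, Gubinelli and
Tortorelli \cite{FGGT} showed that curves of class $C^\gamma$, $\gamma>1/2$,
are integral flat chains. They suggested studying minimal surfaces with such
boundaries, and left open which kind of classical current corresponds to
Brownian motion. In a different context, Gromov \cite{Gromov} proposed to study
the area needed to fill a random loop.

Let $(X_t)_{t\in[0,1]}$ be a Brownian motion in $\R^d$, $d\ge3$, and let
$\Gamma$ be the union of its trace and the segment $[X_0,X_1]$. We consider the
following questions:

\vspace{0.3cm}
a) does $\Gamma$ bound an area minimizing surface?

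\vspace{0.3cm}
b) can the least area spanned by $\Gamma$ be given a finite meaning?
\vspace{0.3cm}

Let $L_m$ be the closed polygon with vertices $X_{k2^{-m}}$, and let $A_m$ be
the least area of an oriented surface, of any topological type, bounded by
$L_m$. A theorem of Werner \cite{Werner} on winding numbers implies that
$A_m\to\infty$. The direct method therefore gives no compactness, and a priori
the diverging area could pile up far from the curve. For question a) we prove
(Theorem \ref{th:plateau}) that this does not happen:
\begin{equation*}
\text{the Brownian loop is the boundary of an area minimizing current $T$.}
\end{equation*}
Outside $\Gamma$ the current $T$ is locally rectifiable with integer
multiplicity. It has infinite area, and it satisfies the Stokes formula
\begin{equation}\label{stokes}
\int_0^1\langle\varphi(X_t),\circ\,dX_t\rangle
=T(d\varphi)+\int_{[X_0,X_1]}\varphi .
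\end{equation}
So the decomposition $\partial T+R$ of \cite{FGGT} survives at the Brownian
exponent, provided that the area of $T$ is only asked to be finite away from
the path.

For question b) we show that $A_m-\kappa_dm$ is bounded in every $L^p$, for a
constant $\kappa_d>0$ (Theorem \ref{th:bounded}). Our main result (Theorem
\ref{th:renorm}) is that
\begin{equation*}
\text{in $\R^3$, $A_m-\kappa_3m$ converges in every $L^p$ to a random variable
$\cA$.}
\end{equation*}
In particular, for a Gaussian random walk in $\R^3$ with $n=2^m$ standard
steps, the least spanning area is $n(\kappa_3\log_2n+\cA_n)$, where $\cA_n$
converges in law to $\cA$.

Let us compare with what is known. Douglas \cite{Douglas} spans any Jordan
curve by a minimal disc, possibly of infinite area. Such discs need not
minimize among surfaces of higher genus, and a Brownian path in $\R^3$ is not
simple. In the plane there is nothing to minimize, because the only filling is
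the winding number; Green formulae for it were proved by Sauzedde
\cite{Sau1,Sau2}. The Sobolev regularity of stochastic currents is studied in
\cite{FGGT,FGR}, and their geometry in the Young regime in
\cite{Zust,Bouafia}. The closest results on question b) concern lattice walks.
R.~Young \cite{Young} obtained the upper bound $O(n\log n)$ by the dyadic
triangulation that we also use, and Schapira and Young \cite{SY} obtained a
lower bound of order $n\log\log n$ from the winding number. Manin \cite{Manin}
found the order of the filling volume for other models of random cycles.

The proofs rest on two ideas. The first is that the Brownian trace can be
collapsed by random Lipschitz maps which at most double areas on average, with
exponential control of the scales involved. Qualitative statements of this kind
for purely unrectifiable sets are due to Pugh \cite{Pugh} and Bate \cite{Bate}.
A hole-filling argument then shows that a minimizer has bounded area at each
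scale. The second idea is that the minimization problem decouples at the rare
places where the path stays for a long time in a small ball. To prove this we
must exclude that many sheets of the minimizer pass through such a ball, and we
do so by averaging a calibration over the resampling of a piece of the path.
Resampling is used in a similar spirit for random field models \cite{AW}, and
the final dyadic decomposition is that of Varadhan's renormalization
\cite{Varadhan}. Uniqueness of $T$, and the convergence in b) for $d\ge4$, are
not proved here; see the last subsection.

\section{Preliminaries on fillings and Brownian polygons}

\subsection{Fillings}

We follow \cite{Fed,Simon}. A \emph{rectifiable current} has integer
multiplicity, finite mass and compact support. We write $\M(R)$ for the mass,
$\|R\|$ for the mass measure and $R\lfloor E$ for the restriction to $E$. A
\emph{filling} of a cycle $Z$ is a rectifiable current $R$ with $\partial R=Z$,
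and $\F(Z)$ is the least mass of a filling. The minimum is attained, and
\emph{minimizers} are supported in the convex hull of the support of $Z$. The
function $\F$ is even and subadditive. The cone construction gives
$\F(Z)\le r\M(Z)$ if $Z$ is supported in a ball of radius $r$. By the
Federer--Fleming theorem, the rectifiable $2$-cycles of bounded mass in a fixed
ball form a compact set for the distance $\F(Z-Z')$.

\begin{lemma}\label{lem:collapse}
Let $0<a\le R/4$. There is a Lipschitz map $\Psi$ of $\R^d$ which is constant
on $\bar B(y,a)$, maps $B(y,R)$ into itself, is the identity outside $B(y,R)$,
and multiplies two-dimensional areas by at most $1+6a^2/R^2$.
\end{lemma}

\begin{proof}
Let $\lambda=(1-3a^2/R^2)^{-1/2}$. Take the radial map whose profile $g(r)$ is
$0$ on $[0,a]$, $\lambda(r-a)$ on $[a,2a]$, and $\lambda\sqrt{r^2-3a^2}$ on
$[2a,R]$. Areas are multiplied by at most
$\max(gg'/r,g^2/r^2)\le\lambda^2\le1+6a^2/R^2$.
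\end{proof}

\subsection{Brownian polygons}

Constants $c,C>0$ depend only on $d$ unless otherwise indicated. A dyadic
interval $w$ of \emph{level} $\ell(w)$ has length $|w|=2^{-\ell(w)}$. We denote
by $\hat X(w)$ the convex hull of $X(w)$ and by $D_w$ its diameter, so that
$ED_w^p\le C_p|w|^{p/2}$. If $I=[s,t]$ has endpoints in $2^{-m}\mathbb Z$, then
$L_m(I)$ is the closed polygon through $X_s,X_{s+2^{-m}},\dots,X_t,X_s$. Let
$\Delta_w$ be the oriented triangle whose vertices are the values of $X$ at the
beginning, middle and end of $w$. For dyadic $u$,
\begin{equation*}
S_m(u)=\sum_{w\subset u,\ \ell(w)<m}\Delta_w
\end{equation*}
is a filling of $L_m(u)$. We omit the interval when it is $[0,1]$, and we set
$A_m=\F(L_m)$ and $a_m=EA_m$. Minimizers are chosen as measurable functions of
the polygon.

\begin{lemma}\label{lem:S}
a) Almost surely $S_m$ converges to a current $S$. For every smooth $1$-form
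$\varphi$, formula (\ref{stokes}) holds a.s.\ with $S$ in place of $T$.

b) Almost surely $A_m\to\infty$, and every compactly supported current with
boundary $\partial S$ has infinite mass in $\R^d\setminus\Gamma$.
\end{lemma}

\begin{proof}
a) Let $\alpha_w$ be the area $2$-vector of $\Delta_w$ and $t_w$ the left
endpoint of $w$. Since $\alpha_w$ is centred and independent of the path before
$t_w$, the sum $\sum_{\ell(w)=\ell}\alpha_w\delta_{X_{t_w}}$ has mean square at
most $C2^{-\ell}$ in $H^{-d}$. On a $2$-form $\psi$ it differs from
$\sum_{\ell(w)=\ell}\Delta_w$ by at most $C\|\nabla\psi\|_\infty\sum D_w^3$,
and $E\sum D_w^3\le C2^{-\ell/2}$. Hence $S_m$ converges. The formula follows
from $S_m(d\varphi)=L_m(\varphi)$ and the Wong--Zakai approximation.

b) Let $\pi$ be the projection on a coordinate plane. The set $\pi(\Gamma)$ has
zero area, and off it the winding numbers $\theta_m$ of $\pi_\#L_m$ converge
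locally uniformly to the winding number $\theta$ of the projected loop. Werner
\cite{Werner} proved that $k^2|\{\theta=k\}|\to1/2\pi$ in $L^2$ as
$k\to\infty$. Thus $\int|\theta|=\infty$ a.s., and
$A_m\ge\int|\theta_m|\to\infty$. If $\partial T=\partial S$, the constancy
theorem gives $\pi_\#T=\pi_\#S$, and this current has density $\theta$ off
$\pi(\Gamma)$.
\end{proof}

We shall also need the polygons $L_m([0,\tau])$. They are the polygons $L_m$ of
the stopped path $X_{t\wedge\tau}$, whose triangles either vanish or lie in
$\hat X(w)$. In Lemmas \ref{lem:layers} and \ref{lem:decay} and in Proposition
\ref{prop:detach}, the symbols $\Delta_w,S_m,L_m$ may refer to the stopped
path, with constants independent of $\tau$. Everything else refers to the whole
path.

\section{The Brownian trace can be collapsed at a bounded cost in area}

\subsection{Good cubes}

Let $K$ be a large power of $2$. We use the $K$-adic grid of half-open cubes,
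shifted by a uniform vector of $[0,1]^d$ independent of $X$. A cube $Q$ of
\emph{generation} $n$ has side $|Q|=K^{-n}$. Let $\mu$ be the occupation
measure of $X$, let $C_0=96d$, and let $\Lambda\ge1$ be a constant.

\begin{definition}
A cube $Q$ is good if $\mu(Q)\le\Lambda|Q|^2$ and $Q$ has a child $Q^*$, with
centre at distance more than $|Q|/4$ from $\partial Q$, such that
\begin{equation*}
\mu(Q^*)\ge(4C_0+2)\Lambda|Q^*|^2 .
\end{equation*}
We fix one such child and call it the core of $Q$. We put $\iota=1$ on cores,
$\iota=-2C_0K^{-2}$ on the other children of good cubes, and $\iota=0$ on the
children of all other cubes.
\end{definition}

Let $t$ be uniform in $[0,1]$ and independent of the rest, and let $Q_n$ be the
cube of generation $n$ containing $X_t$.

\begin{lemma}\label{lem:drift}
One can choose $\Lambda$, $K$ and $\varepsilon\in(0,1]$ so that, for all
$p\ge0$ and $N\ge1$,
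\begin{equation*}
P\big(\iota(Q_{p+1})+\dots+\iota(Q_{p+N})<\varepsilon N\big)\le Ce^{-cN}.
\end{equation*}
\end{lemma}

\begin{proof}
Below, $n$ ranges over $p\le n<p+N$.

\textbf{Step 1} (few cubes are heavy). Given $t$, extend $X_{t\pm\cdot}-X_t$ to
two independent Brownian motions on $[0,\infty)$. The moduli of their first
three coordinates are Bessel processes, and $\mu(Q_n)$ is at most the time
these spend below $\sqrt dK^{-n}$. By Williams' theorem \cite[Ch.~XI]{RY}, the
total occupation density of a three-dimensional Bessel process started at $0$
has the law of $x\mapsto|W_x|^2$, where $W$ is a planar Brownian motion. So
$\sum_nK^{2n}\mu(Q_n)$ is dominated by the sum of two independent copies of
\begin{equation*}
q=\int_0^\infty V(x)|W_x|^2dx,\qquad
V(x)=\sum_nK^{2n}1_{\{x\le\sqrt dK^{-n}\}}\le\frac{2d}{x^2}.
\end{equation*}
This Gaussian quadratic form has trace $Eq=dN$ and, by Hardy's inequality, norm
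at most $8d$. Hence $Ee^{q/(32d)}\le e^{N/16}$. We can therefore fix $\Lambda$,
\emph{independently of $K$}, so that with probability at least $1-e^{-N}$ there
are at most $4^{-d}N/16$ values of $n$ with $\mu(Q_n)>\Lambda K^{-2n}$.

\textbf{Step 2} (many cubes have a heavy child). Suppose $t\le1/2$; otherwise
reverse time. Let $\sigma_n$ be the exit time of $X_{t+\cdot}-X_t$ from
$B(0,K^{-n}/32)$. Starting at $\sigma_{n+1}$, follow the path through $K/32-1$
successive exits from balls of radius $K^{-n-1}$, each centred at the current
position. They all take place before $\sigma_n$. Each lasts more than
$3^d(4C_0+2)\Lambda K^{-2n-2}$ with a positive probability that does not depend
on $K$. We fix $K$ so large that at least one of them does so with probability
at least $1/2$.

Let $G_n$ be the event that this happens and that $X_t$ lies in the cube
concentric with $Q_n$ of side $|Q_n|/4$. By the strong Markov property and the
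random shift of the grid, the $G_n$ are independent, with probability at least
$4^{-d}/2$. A ball of radius $K^{-n-1}$ meets at most $3^d$ cubes of generation
$n+1$. So, for $K$ large, $Q_n$ has a child as in the definition whenever $G_n$
holds and $\sigma_n\le1/2$. Since $P(\sigma_n>1/2)\le CK^{-2n}$, outside an
event of probability $Ce^{-cN}$ this is the case for at least $4^{-d}N/8$
values $n\ge p+N/2$. By Step 1, at least $4^{-d}N/16$ of the cubes $Q_n$ are
then good.

\textbf{Step 3} (conclusion). Given $X$ and the grid, $(Q_n)$ is a Markov chain
with transition probabilities $\mu(Q_{n+1})/\mu(Q_n)$. From a good cube it
moves to the core with probability at least $(4C_0+2)K^{-2}$. The conditional
mean of $2^{-\iota(Q_{n+1})}$ is then at most
\begin{equation*}
1+2C_0K^{-2}-(2C_0+1)K^{-2}=1-K^{-2}.
\end{equation*}
From any other cube it is $1$. Thus, if $g$ is the number of good $Q_n$, the
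variable $2^{-\sum\iota(Q_{n+1})}(1-K^{-2})^{-g}$ has mean at most $1$.
Markov's inequality and Step 2 give the result for small $\varepsilon$.
\end{proof}

\subsection{Layers}

We may assume that $\nu=2/\varepsilon$ is an integer. Define a height $h$ by
$h=0$ on generation $0$ and
\begin{equation*}
h(Q')=\min\{\varepsilon n,\ h(Q)+\iota(Q')\}
\end{equation*}
when $Q'$ is a child of $Q$ and has generation $n$. Let $\cQ_i$ be the family
of maximal cubes with $h\ge2i$, and let $\Omega_i$ be their union. Then
$\R^d=\Omega_0\supset\Omega_1\supset\cdots$, and a cube $Q\in\cQ_i$ satisfies
\begin{equation*}
2i\le h(Q)<2i+1,\qquad |Q|\le r_i:=K^{-\nu i}=2^{-bi/2},
\end{equation*}
where $b=2\nu\log_2K$. The height increases only at cores. Hence for $i\ge1$
the cubes of $\cQ_i$ are cores; they meet the trace and satisfy
$\mu(Q)\ge|Q|^2$.

\begin{lemma}\label{lem:layers}
a) If $\ell\ge bi$, then
\begin{equation*}
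\sum_{\ell(w)=\ell}|w|\,P\big(\hat X(w)\text{ lies in no cube of }\cQ_i\big)
\le Ce^{-c(\ell-bi)}.
\end{equation*}

b) If $\ell\le bi$, then
$E\sum_{\ell(w)=\ell}\|\Delta_w\|(\Omega_i)\le C2^{-(bi-\ell)/2}$.

c) The variables $s_i^*=\sum_w\|\Delta_w\|(\Omega_i\setminus\Omega_{i+1})$
satisfy $Es_i^*\le C$.
\end{lemma}

\begin{proof}
a) Let $n=\nu i+q$. We have
$h(Q_n)=\min_{p\le n}(\varepsilon p+\sum_{p<n'\le n}\iota(Q_{n'}))$. If this is
less than $2i=\varepsilon n-\varepsilon q$, then, as $\iota\ge-1$, the event of
Lemma \ref{lem:drift} occurs for a window ending at $n$ of some length
$N\ge\varepsilon q/2$. So $Q_n$ lies in a cube of $\cQ_i$ except with
probability $Ce^{-cq}$. By the random shift, $\hat X(w)$ meets two cubes of
generation $n$ with probability at most $C2^{-\ell/2}K^n$. Take
$q=\lfloor(\ell-bi)/(4\log_2K)\rfloor$.

b) We may assume $i\ge1$. A triangle meets $Q\in\cQ_i$ in an area at most
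$C|Q|^2\le C\mu(Q)$. Hence $\|\Delta_w\|(\Omega_i)$ is at most $C$ times the
time spent by $X$ within distance $r=\sqrt d\,r_i$ of $\Delta_w$. Condition on
the three vertices, and let $D$ be the diameter of the triangle. Then $X_s$ is
an isotropic Gaussian vector of variance at least $\sigma/2$, where $\sigma$ is
the distance from $s$ to the set formed by $0$ and the three conditioning
times. As $d\ge3$, the mean time in question is at most
\begin{equation*}
C\int_0^\infty\min\Big\{1,\frac{(D+r)^2}{\sigma}\Big\}
\frac{r}{\sqrt\sigma}\,d\sigma\le Cr(D+r).
\end{equation*}
Take the expectation and sum over the $2^\ell$ intervals.

c) Use b) for $\ell\le bi$. For $\ell\ge b(i+1)$ use a) for the layer $i+1$,
together with $\M(\Delta_w)\le D_w^2$ and the Schwarz inequality. Each of the
remaining levels contributes at most $C$.
\end{proof}

\begin{lemma}\label{lem:local}
Let $Z$ be a rectifiable $2$-cycle, $Q\in\cQ_i$ and $\eta>0$. There is a
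rectifiable cycle $Z_Q$ supported in $\bar Q$ such that
\begin{equation*}
\M\big(Z_Q-Z\lfloor(Q\cap\Omega_{i+1})\big)
\le3\|Z\|(Q\setminus\Omega_{i+1})+\eta .
\end{equation*}
\end{lemma}

\begin{proof}
We assign numbers $J\in[0,2)$ to the descendants of $Q$, starting from
$J(Q)=1$. If a cube $P$ is not good, or if $J(P)=0$, its children inherit
$J(P)$. Otherwise let $x=\min\{J(P),2-J(P)\}$. We \emph{activate} $P$ with
probability $x/J(P)$, independently for different cubes, and we set
\begin{equation*}
J(P^*)=J(P)-x,\qquad
J(P')=J(P)+C_0K^{-2}x\quad\text{for the other children }P'.
\end{equation*}
As long as $J>0$, the quantity $\log_2(2-J)$ increases by at least $\iota$ at
each step. It starts from $0$ and is less than $1$ when $J>0$. From $Q$ to a
cube of $\cQ_{i+1}$ the height, and hence the sum of the $\iota$, increases by
more than $1$. Therefore $J=0$ on these cubes.

Let $\Psi_P$ be the map of Lemma \ref{lem:collapse} about the centre of $P^*$,
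with $a=\sqrt d|P^*|$ and $R=|P|/4$. It preserves $P$, is the identity outside
$P$ and is constant on $P^*$. It multiplies areas by at most $1+C_0K^{-2}$. Let
$\Pi$ be the composition of the $\Psi_P$ over the finitely many activated cubes
of generation less than $n$, the smaller cubes acting first.

Under $\Pi$, the mass lying in a cube $P'$ of generation $n$ is multiplied at
most by a product of independent factors, one for each ancestor $P\subset Q$.
The factor is $1$ if $P$ is not activated. If $P$ is activated, it is $0$ when
$P'\subset P^*$ and $1+C_0K^{-2}$ otherwise. The mean of the product is
$J(P')$. So for large $n$ some realization satisfies
\begin{equation*}
\M(\Pi_\#(Z\lfloor Q))\le2\|Z\|(Q\setminus\Omega_{i+1})+\eta .
\end{equation*}
Take $Z_Q=Z-\Pi_\#Z=Z\lfloor Q-\Pi_\#(Z\lfloor Q)$.
\end{proof}

When the lemma is applied to countably many disjoint cubes, we choose the
errors $\eta$ with an arbitrarily small sum. The series $\sum Z_Q$ then
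converges in mass.

\section{Brownian loops bound area minimizing currents}

Let $T_m$ be any minimizer for $L_m$, and let $Z=T_m-S_m$, which is a cycle.
Put $\vartheta=3/4$. For $Q\in\cQ_i$ and $q\ge0$ write
\begin{equation*}
z_q(Q)=\|Z\|(Q\cap\Omega_{i+q}\setminus\Omega_{i+q+1}),\qquad
s_q(Q)=\|S_m\|(Q\cap\Omega_{i+q}\setminus\Omega_{i+q+1}).
\end{equation*}

\begin{lemma}\label{lem:decay}
a) For $Q\in\cQ_i$ and $l\ge0$,
\begin{equation*}
z_l(Q)\le4\vartheta^lz_0(Q)+C\sum_{q\ge0}\vartheta^{|q-l|}s_q(Q).
\end{equation*}

b) $\|Z\|(\Omega_l\setminus\Omega_{l+1})\le
z_l^*:=C\sum_q\vartheta^{|q-l|}s_q^*$. The variables $z_l^*$ depend neither on
$m$ nor on the minimizer, and $Ez_l^*\le C$.
\end{lemma}

\begin{proof}
a) We omit $Q$ from the notation. For $0\le p<q$ consider the cycle
\begin{equation*}
Z'=\sum_{P\subset Q,\ P\in\cQ_{i+p}}Z_P-\sum_{P\subset Q,\ P\in\cQ_{i+q}}Z_P
\end{equation*}
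and the set $B=Q\cap\Omega_{i+p+1}\setminus\Omega_{i+q+1}$. By Lemma
\ref{lem:local}, $\M(Z'-Z\lfloor B)\le3z_p+3z_q+\eta$. Minimality gives
\begin{equation*}
\M(T_m)\le\M(T_m-Z')\le\M(T_m)-\|T_m\|(B)+\|S_m\|(B)+3z_p+3z_q+\eta .
\end{equation*}
Since $\|Z\|\le\|T_m\|+\|S_m\|$, we obtain
\begin{equation}\label{band}
z_{p+1}+\dots+z_q\le3z_p+3z_q+2(s_{p+1}+\dots+s_q).
\end{equation}
Let $f(n)$ and $g(n)$ be the sums of the $z_q$ and of the $s_q$ over
$|q-l|\le n$. Apply (\ref{band}) with $p=\max\{l-n-1,0\}$ and $q=l+n+1$. This
gives $f(n)\le3(f(n+1)-f(n))+2g(n+1)+4z_01_{\{n\ge l\}}$, that is,
\begin{equation*}
f(n)\le\vartheta f(n+1)+\tfrac12g(n+1)+z_01_{\{n\ge l\}} .
\end{equation*}
As $f$ is bounded and $f(0)=z_l$, iteration proves a).

b) Repeat the argument with $\R^d$ in place of $Q$ and $i=0$. When $n\ge l$,
use $Z$ itself instead of the first sum in $Z'$. In that case (\ref{band})
becomes $z_0+\dots+z_q\le3z_q+2(s_0+\dots+s_q)$, and the term with $z_0$
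disappears.
\end{proof}

We can now answer question a).

\begin{theorem}\label{th:plateau}
Let $d\ge3$. Almost surely, every sequence of minimizers $T_m$ of the polygons
$L_m$ has a subsequence which converges in the sense of currents in $\R^d$.
Every such limit $T$ has the following properties.

a) $T=S+\partial V$, where $V$ is a rectifiable $3$-current. In particular the
right-hand side of (\ref{stokes}) is a pathwise realization of the Stratonovich
integral.

b) In $\R^d\setminus\Gamma$ the current $T$ is locally rectifiable with integer
multiplicity, and has infinite mass. For $r\le1/2$, its mass in
$\{\dist(\cdot,\Gamma)>r\}$ is bounded by a random variable of mean at most
$C\log(1/r)$.

c) $T$ is area minimizing, even against cycles that cross $\Gamma$. Precisely,
for every compact $E$ disjoint from $\Gamma$ and every rectifiable $2$-cycle
$Z'$,
\begin{equation*}
\|T\|(E)\le\|T+Z'\|(E)+\|Z'\|(\R^d\setminus E).
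\end{equation*}
If $d=3$, the support of $T$ is a smooth embedded minimal surface outside
$\Gamma$.
\end{theorem}

\begin{proof}
\textbf{Step 1} (compactness). Fix $m$, and put $Z=T_m-S_m$ and
$Z^{(i)}=\sum_{Q\in\cQ_i}Z_Q$, with total error $\eta\le1$. Then
\begin{equation*}
\M(Z-Z^{(i)})\le4(z_0^*+\dots+z_i^*)+1 .
\end{equation*}
The difference $Z^{(l)}-Z^{(l+1)}$ is a sum of cycles, each supported in a
closed cube of $\cQ_l$, with total mass at most $3z_l^*+4z_{l+1}^*+2$. Moreover
$\F(Z^{(l)})\le Cr_l(\M(Z)+1)\to0$. The cone construction therefore gives
\begin{equation*}
\F(Z^{(i)})\le C\sum_{l\ge i}r_l(z_l^*+1),
\end{equation*}
which a.s.\ tends to $0$ as $i\to\infty$. Both bounds are uniform in $m$, and
all the supports lie in a fixed ball. So the cycles $T_m-S_m$ form a totally
bounded set for the distance $\F$. Along a subsequence
$T_m-S_m=\partial V+\partial V_m$, with $V,V_m$ rectifiable and $\M(V_m)\to0$.
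Together with Lemma \ref{lem:S} this proves a).

\textbf{Step 2} (local mass). Let $O=\{\dist(\cdot,\Gamma)>r\}$. This set is
disjoint from $\Omega_i$ as soon as $i\ge1$ and $\sqrt d\,r_i\le r$. Hence
$\|T_m\|(O)\le\sum_{l<i}(z_l^*+s_l^*)$. For large $m$ the current $T_m$ has no
boundary in $O$. The closure theorem and Lemma \ref{lem:S} give b).

\textbf{Step 3} (minimality). For large $m$ we have $S_m=S$, and hence
$T_m-T=\partial V_m$, near $\bar O$. By slicing, for a.e.\ $r$ and along a
further subsequence,
\begin{equation*}
\partial(V_m\lfloor O)=(T_m-T)\lfloor O+R_m,\qquad\M(R_m)\to0 .
\end{equation*}
Comparing $T_m$ with $T_m-\partial(V_m\lfloor O)+Z'$ we find
\begin{equation*}
\|T_m\|(O)\le\|T+Z'\|(O)+\|Z'\|(\R^d\setminus O)+\M(R_m).
\end{equation*}
By lower semicontinuity, c) holds with $O$ in place of $E$. It follows for
$E\subset O$, because $\|T+Z'\|\le\|T\|+\|Z'\|$ on $O\setminus E$. The last
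claim is the interior regularity of area minimizing surfaces in $\R^3$
\cite{Fleming}.
\end{proof}

\begin{remark}
Formula (\ref{stokes}) is really a property of the surface, because a current
of the form $S+\partial V$ is determined by its restriction to
$\R^d\setminus\Gamma$. Indeed, the projections of $\Gamma$ on the coordinate
planes have zero area, so a flat $2$-chain supported in $\Gamma$ vanishes
\cite[4.1.20]{Fed}.
\end{remark}

\section{The least area is linear in $m$ up to a bounded error}

Fix $m$ and a minimizer $T$ of $L_m$, possibly for the stopped path. We want to
know how much it costs to detach from $T$ a filling of a piece of the polygon.

\begin{definition}
A cube $Q$ is pure for an interval $I$ if $\mu(Q)>0$ and almost every time at
which $X\in Q$ belongs to $I$. The territory of $I$ is the union of the cubes
that are pure for $I$. The detachment cost of $I$ is
\begin{equation*}
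e(I)=\inf\M(R-T\lfloor E),
\end{equation*}
where $R$ ranges over the fillings of $L_m(I)$ and $E$ over the Borel subsets
of the territory of $I$.
\end{definition}

It is enough to take for $E$ finite unions of cubes, so $e(I)$ is a random
variable. Two cubes are nested or disjoint, so non-overlapping intervals have
disjoint territories. If $I_1,\dots,I_n$ do not overlap, we may write
$T=(T-\sum R_k)+\sum R_k$ with nearly optimal $R_k$, and we get
\begin{equation}\label{split}
0\le\F\Big(L_m-\sum_kL_m(I_k)\Big)+\sum_k\F(L_m(I_k))-\F(L_m)\le2\sum_ke(I_k).
\end{equation}

\begin{proposition}\label{prop:detach}
Let $j\le m$ and $k\ge1$. For the dyadic intervals $u\subset[0,\tau]$ of level
$j$ we have $e(u)\le C\Sigma_k(u)+e_k(u)$, where $e_k(u)\ge0$ and
\begin{equation*}
\Sigma_k(u)=\sum_{w\subset u,\ \ell(w)<j+6bk}\M(\Delta_w),\qquad
E\sum_ue_k(u)\le Ce^{-ck}.
\end{equation*}
\end{proposition}

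Notice that $\|\Sigma_k(u)\|_{L^p}\le C_pk|u|$.

\medskip
\begin{proof}
\textbf{Step 1} (the fillings). Let $i=\lceil j/b\rceil$ and $Z=T-S_m$.
Consider the cubes that are pure for $u$ and belong to $\cQ_{i+l}$ for some
$l\ge k$. Let $\mathcal P_u$ be the family of the maximal ones, and write
$l=l(P)$ for $P\in\mathcal P_u$. Set
\begin{gather*}
R_u=S_m(u)+\sum_{P\in\mathcal P_u}\ \sum_{Q\subset P,\ Q\in\cQ_{i+2l(P)}}Z_Q,\\
E_u=\bigcup_{P\in\mathcal P_u}P\cap\Omega_{i+2l(P)+1},\qquad
E_u'=\bigcup_{P\in\mathcal P_u}P\cap\Omega_{i+3l(P)}\subset E_u,\\
x(u)=\|S_m(u)\|(\R^d\setminus E_u')
+\|S_m-S_m(u)\|\Big(\bigcup\mathcal P_u\Big).
\end{gather*}
The current $R_u$ fills $L_m(u)$. Comparing it with $T\lfloor E_u$ by means of
Lemma \ref{lem:local}, we get $e(u)\le x(u)+3\sum_Pz_{l(P)}(P)$.

Now apply Lemma \ref{lem:decay} a) to each $P$. The terms $s_q(P)$ with
$q<2l(P)$ add up to at most $x(u)$. The other terms, summed over all $u$ and
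$P$, are at most
\begin{equation*}
C\sum_{l\ge k}\Big(\vartheta^lz^*_{i+l}
+\sum_{q\ge2l}\vartheta^{q-l}s^*_{i+l+q}\Big),
\end{equation*}
which has mean at most $C\vartheta^k$. It remains to estimate $x(u)$.

\textbf{Step 2} (regular intervals). Let $w$ have level $j+\lambda$, let $u(w)$
be its ancestor of level $j$, and put $l=\lfloor\lambda/(6b)\rfloor$. Call $w$
\emph{regular} if $\hat X(w)$ lies in a cube of $\cQ_{i+3l}$ and the cube of
side $r_{i+l}$ containing it is pure for $u(w)$.

For $t\in u$, the probability that $X([0,1]\setminus u)$ comes within distance
$r$ of $X_t$ is at most $Cr\dist(t,\partial u)^{-1/2}$. This follows from the
formula for the probability of hitting a ball in dimension $d\ge3$. Averaging
over $t$, with $r=\sqrt d\,r_{i+l}$, gives $C2^{-bl/2}$. Together with Lemma
\ref{lem:layers} a) and the Schwarz inequality we obtain
\begin{equation}\label{irreg}
E\sum_{\ell(w)=j+\lambda}\M(\Delta_w)1_{\{w\text{ not regular}\}}
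\le Ce^{-c\lambda}.
\end{equation}

\textbf{Step 3} (conclusion). Let $w\subset u$ be regular with
$\lambda\ge6bk$. The cube of $\cQ_{i+l}$ containing $\hat X(w)$ is pure for
$u$, so it lies in some $P\in\mathcal P_u$ with $l(P)\le l$. Hence
$\Delta_w\subset E_u'$. By (\ref{irreg}), the first term of $x(u)$ is at most
$\Sigma_k(u)$ plus a remainder whose sum over $u$ has mean at most $Ce^{-ck}$.

For the second term, recall that the sets $\bigcup\mathcal P_u$ are disjoint
subsets of $\Omega_{i+k}$. By Lemma \ref{lem:layers} b), the triangles of level
at most $j+bk/2$ contribute at most $C2^{-bk/4}$ in mean. A regular triangle of
higher level lies in the territory of $u(w)$ and contributes nothing. The
others are covered by (\ref{irreg}).
\end{proof}

\begin{theorem}\label{th:bounded}
For every $d\ge3$ there is $\kappa=\kappa_d>0$ such that
\begin{equation*}
\kappa m\le EA_m\le\kappa m+C,\qquad
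\sup_m\|A_m-\kappa m\|_{L^p}<\infty\quad\text{for all }p<\infty .
\end{equation*}
\end{theorem}

\begin{proof}
We have $L_m=L_j+\sum_{\ell(u)=j}L_m(u)$, and the $\F(L_m(u))$ are independent
copies of $2^{-j}A_{m-j}$. By (\ref{split}) and Proposition \ref{prop:detach}
with $k=1$,
\begin{equation*}
a_j+a_{m-j}-C\le a_m\le a_j+a_{m-j}.
\end{equation*}
Fekete's lemma gives $\kappa=\inf a_m/m=\sup(a_m-C)/m$. This is positive
because $a_m\to\infty$ by Lemma \ref{lem:S}.

Let $u^\pm$ be the halves of $u$, and put
\begin{equation*}
\xi_m(u)=\F(L_m(u^-))+\F(L_m(u^+))-\F(L_m(u)).
\end{equation*}
For $u=[0,1]$, inequality (\ref{split}) gives
$-\M(\Delta_u)\le\xi_m(u)\le2e(u^-)+2e(u^+)$. Proposition \ref{prop:detach}
with $k=\lceil\sqrt x\rceil$ shows that $P(\xi_m(u)>x)$ decays faster than any
power of $x$, uniformly in $m$. By scaling, $\|\xi_m(u)\|_{L^p}\le C_p|u|$ for
every $u$. Now
\begin{equation*}
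A_m-a_m=-\sum_{j<m}\ \sum_{\ell(u)=j}\big(\xi_m(u)-E\xi_m(u)\big).
\end{equation*}
The terms of a given level are independent, so the inner sum has $L^p$ norm at
most $C_p2^{-j/2}$.
\end{proof}

\section{In dimension three the renormalized area exists}

From now on $d=3$. The detachment cost of a typical interval is comparable to
its length. We shall find rare intervals for which it is much smaller.

\subsection{Calibrations with a gap}

Let $\cW$ be the set of divergence free vector fields with $|\omega|\le1$ a.e.,
identified with closed $2$-forms. It is convex, and it is compact and
metrizable in the weak$^*$ topology. Let $\omega_\sigma$ be the mollification
of $\omega$ by a fixed even kernel, rescaled to have support in $B(0,\sigma)$.

If $R$ fills a closed polygon $L$, then $R(\omega_\sigma)$ depends only on $L$,
and $|R(\omega_\sigma)-R(\omega_{\sigma'})|\le(\sigma+\sigma')\M(L)$. The limit
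$\langle L,\omega\rangle$ as $\sigma\to0$ is therefore jointly continuous in
$\omega$ and the vertices of $L$. In codimension one, the least mass of a
filling is the same with real and with integer coefficients \cite{Fed74}. By
the Hahn--Banach theorem,
\begin{equation*}
\F(L)=\max_{\omega\in\cW}\langle L,\omega\rangle .
\end{equation*}
A maximizer is called a \emph{calibration} of $L$.

Let $c_0$ be a small absolute constant. We say that $\omega$ has a
\emph{$\delta$-gap} in $B(y,s)$ if $|\omega_{c_0\delta s}|<1-\delta$ on
$\bar B(y,s)$. This is an open condition on $(\omega,y)$.

\begin{lemma}\label{lem:gap}
Suppose that $\omega$ has a $\delta$-gap in $B(y,s)$ and that the closed
polygon $L$ does not meet this ball. Then every filling $R$ of $L$ satisfies
\begin{equation*}
\|R\|(B(y,s/2))\le C\delta^{-1}\big(\M(R)-\langle L,\omega\rangle\big).
\end{equation*}
\end{lemma}

\begin{proof}
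We may assume that $y=0$, $s=1$ and, after a slight mollification, that
$\omega$ is smooth. Put $\sigma=c_0\delta$. In $B_1$ the current $R$ is a sum
of boundaries of sets of finite perimeter, and their masses add up
\cite[\S27]{Simon}. So it suffices to prove, for one such set $E$ with normal
$n_E$, that
\begin{equation*}
\operatorname{Per}(E;B_{1/2})\le Cg/\delta,\qquad
g=\int_{B_1\cap\partial^*E}(1-\omega\cdot n_E)\,d\mathcal H^2 .
\end{equation*}
Let $V(r)=|E\cap B_r|$. The divergence theorem gives
\begin{equation}\label{div}
\operatorname{Per}(E;B_r)\le g+V'(r)\quad\text{for a.e. }r<1 .
\end{equation}
In particular $\operatorname{Per}(E;B_1)\le g+4\pi$, which settles the case
$g\ge\sigma$.

Let $g<\sigma$. Take a cutoff $\chi\in C_c^\infty(B_1)$, $0\le\chi\le1$, equal
to $1$ on $B_{3/4}$. The field $1_E\nabla\chi$ has total variation at most $C$,
so
\begin{equation*}
\Big|\int_{\partial^*E}\chi\,(\omega-\omega_\sigma)\cdot n_E\,d\mathcal H^2\Big|
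=\Big|\int(\omega-\omega_\sigma)\cdot1_E\nabla\chi\Big|\le C\sigma .
\end{equation*}
Hence $\delta\operatorname{Per}(E;B_{3/4})\le C\sigma$. Replacing $(E,\omega)$
by $(E^c,-\omega)$ if necessary, the relative isoperimetric inequality gives
$V(3/4)\le Cc_0^{3/2}$.

We finish with De Giorgi's density argument. If $V'>g$ a.e.\ on $(1/2,3/4)$,
then $V>0$ there, and (\ref{div}) with the isoperimetric inequality gives
$cV^{2/3}\le3V'$. This forces $V(3/4)\ge c$, which is false for small $c_0$. So
$V'(r)\le g$ on a set of positive measure in $(1/2,3/4)$, and (\ref{div}) gives
$\operatorname{Per}(E;B_{1/2})\le2g$.
\end{proof}

The next lemma says that, when a piece of the path is removed, the rest has an
approximate calibration with a gap at most nearby points. Fix $j\le m$ and
$\tau\in(0,1]\cap2^{-j}\mathbb Z$. Let $u\subset[0,\tau]$ be a random dyadic
interval of level $j$, independent of $X$, which takes each value with
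probability at most $2^{1-j}$. Use Brownian scaling to make $|u|=1$, and put
the origin at the initial point of $X(u)$. Let
\begin{equation*}
Y=L_m([0,\tau])-L_m(u).
\end{equation*}
Let $\mathcal Y$ be the $\sigma$-field generated by $u$, the increments of $X$
on $[0,\tau]\setminus u$, and the increment $\zeta$ of $X$ over $u$. Finally,
let $y$ be uniform in $B(0,1)$ and independent of all this.

\begin{lemma}\label{lem:resample}
For every $\beta>0$ there is $n_0$ with the following property. If
$m-j\ge n_0$, there is a $\mathcal Y$-measurable $\bo\in\cW$ such that, with
probability at least $1-\beta$:

a) $\F(Y)\le\langle Y,\bo\rangle+n_0$;

b) for some $\delta\ge1/n_0$ and $s\in[1/n_0,1]$, the field $\bo$ has a
$\delta$-gap in $B(y,s)$, and this ball meets neither $Y$ nor
$X([0,\tau]\setminus u)$.
\end{lemma}

\begin{proof}
Let $\omega$ be a measurably chosen calibration of $L_m([0,\tau])$, and let
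$\bo=E[\omega\,|\,\mathcal Y]$.

\textbf{Step 1} (the deficit and the distance to the path). By (\ref{split}),
\begin{equation*}
\langle Y,\omega\rangle\ge\F(L_m([0,\tau]))-\F(L_m(u))\ge\F(Y)-2e(u).
\end{equation*}
In the present units $Ee(u)\le C$, by Proposition \ref{prop:detach}. So the
nonnegative variable $\F(Y)-\langle Y,\bo\rangle$ has mean at most $C$, and a)
holds with probability $1-\beta/3$ if $n_0$ is large.

Let $s_1$ be small and choose $q$ with $2^{-q}\approx s_1^2$. If $m-j\ge q$,
the two sets in b) are covered by two segments and by the hulls $\hat X(w)$,
where $w$ has length $2^{-q}$ and lies outside $u$. Let $t_w$ be the endpoint
of $w$ nearest to $u$. Then $X_{t_w}-y$ is independent of $D_w$ and has density
at most $C\min\{1,\dist(w,u)^{-3/2}\}$. Summing over $w$, we see that
$B(y,s_1)$ meets one of the two sets with probability at most $Cs_1$. Fix
$s_1\le1$ so that this is less than $\beta/3$.

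\textbf{Step 2} ($\omega$ nearly calibrates the pieces of $X(u)$). Fix $\ell$
and $k$ with $j+\ell+k\le m$. For $w$ of level $j+\ell$ put
$P_w=L_{j+\ell+k}(w)$. Then
\begin{equation*}
L_m([0,\tau])=L_{j+\ell}([0,\tau])+\sum_wP_w+\sum_{\ell(w')=j+\ell+k}L_m(w').
\end{equation*}
Apply (\ref{split}) and Proposition \ref{prop:detach} twice, with the cutoffs
$m$ and $j+\ell+k$. In the original units, the sum of $\F$ over the terms on
the right exceeds $\F(L_m([0,\tau]))$ by at most $C$ in mean. For each term
$\langle\cdot,\omega\rangle\le\F$, and there is equality on the left. Keeping
only the intervals $w\subset u$ and rescaling, we get
\begin{equation}\label{block}
E\sum_{w\subset u}\big(\F(P_w)-\langle P_w,\omega\rangle\big)\le C,
\end{equation}
with $C$ independent of $\ell$ and $k$.

\textbf{Step 3} (passage to the limit). Let $O_n$ be the open set of pairs
$(\bo,y)$ such that $\bo$ has a $\delta$-gap in $B(y,s)$ for some
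$\delta\ge1/n$ and $s\in[1/n,s_1]$. If the lemma fails, then for each large $n$
there are data with $m-j\ge n$ and $P((\bo,y)\in O_n)\le1-\beta/3$. Let $B$ be
the path on $u$; it is a Brownian motion on $[0,1]$ with $B_1=\zeta$. Along a
subsequence $(\omega,\bo,B,y)$ converges in law. We keep the same letters for
the limit, which has the following properties:

(i) $B_t-t\zeta$ is a Brownian bridge independent of $(\bo,\zeta)$, and $y$ is
independent of $\bo$;

(ii) $E[\omega\,|\,\bo]=\bo$;

(iii) (\ref{block}) holds for all $\ell$ and $k$;

(iv) $P((\bo,y)\in O_n)\le1-\beta/3$ for every $n$.

If $y$ is a Lebesgue point of $\bo$ with $|\bo(y)|<1$, then $(\bo,y)$ belongs
to some $O_n$. So by (iv) the set $U=\{|\bo|=1\}$ has positive volume with
positive probability.

\textbf{Step 4} (contradiction). By (ii), the integral of $1-\omega\cdot\bo$
over the intersection of $U$ with any ball has mean zero. Hence $\omega=\bo$
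a.e.\ on $U$. Let $t$ be uniform in $(0,1)$ and independent of the rest. By
(i), the law of $B_t$ given $\bo$ has an everywhere positive density. So with
positive probability $B_t$ is a density point of $U$ and a Lebesgue point of
$\bo$. On this event $G$ it is also a Lebesgue point of $\omega$, with some
value $\omega_0$.

Let $w$ be the dyadic interval of length $2^{-\ell}$ containing $t$, and dilate
by $2^{\ell/2}$ about $B_t$. For fixed $k$, the dilated polygons $P_w$ form a
tight family as $\ell\to\infty$. On $G$ the dilated fields converge to the
constant $\omega_0$. By joint continuity,
$2^\ell\langle P_w,\omega-\omega_0\rangle\to0$ in probability on $G$. Now write
\begin{equation*}
2^\ell\F(P_w)=2^\ell\big(\F(P_w)-\langle P_w,\omega\rangle\big)
+2^\ell\langle P_w,\omega_0\rangle+2^\ell\langle P_w,\omega-\omega_0\rangle .
\end{equation*}
The left side has the law of $A_k$. The first term on the right has mean at
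most $C$, by (iii). The second is bounded by the norm of the vector area of
$P_w$, multiplied by $2^\ell$. This has mean at most $C$ uniformly in $k$,
because the $2$-vectors $\alpha_{w'}$ of Lemma \ref{lem:S} are orthogonal in
$L^2$. Therefore
\begin{equation*}
P(G)\le P(A_k\le2M+1)+C/M\qquad\text{for all $k$ and $M$.}
\end{equation*}
Let $k\to\infty$, using Lemma \ref{lem:S}, and then $M\to\infty$. We find
$P(G)=0$, a contradiction.
\end{proof}

\subsection{Marked intervals are cheap to detach}

Fix $\rho\in(0,1)$ and two powers of two, $N\ge2$ and $1/\alpha\ge4$. In a
dyadic interval $w$ we use Brownian scaling to make $|w|=2N$. Choose an integer
uniformly in $\{0,\dots,N-1\}$, and let $v=v(w)$ be the interval of length $N$
which starts at that distance from the left endpoint of $w$. Split $v$ into
three consecutive intervals $v_1,v_0,v_2$, of lengths $\alpha$, $N-2\alpha$,
$\alpha$. Let $\zeta_1,\zeta_2$ be the increments of $X$ over $v_1,v_2$, and
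let $y$ be the initial point of $X(v_0)$.

\begin{definition}
The interval $v$ is marked if $X(v_0)\subset B(y,\rho)$, if
$|\zeta_1|,|\zeta_2|\le1$, and if a coin with success probability
$\exp((|\zeta_1|^2+|\zeta_2|^2-2)/(2\alpha))$ succeeds.
\end{definition}

The offsets and coins use independent randomness for different $w$. The coin is
designed so that, given that $v$ is marked, $\zeta_1$ and $\zeta_2$ are uniform
in the unit ball. They are then independent of each other and of the increments
outside $v_1\cup v_2$, and the path on $v_1$ and $v_2$ consists of Brownian
bridges. The probability $p_*$ of being marked does not depend on $w$, and
\begin{equation}\label{pstar}
\log(1/p_*)\le C_\rho N+1/\alpha,
\end{equation}
with $C_\rho\ge1$. Thus on a marked interval the path jumps quickly to a nearly
uniform position, stays there for a long time, and leaves quickly.

\begin{proposition}\label{prop:mark}
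For every $\beta\in(0,1)$ there are $\rho,N,\alpha,m_1$ with the following
property. Let $j\ge0$ and $m\ge j+m_1$. Let $w$ be uniform among the dyadic
intervals of level $j$, and let $v=v(w)$. Then, for a minimizer $T$ of $L_m$,
\begin{equation*}
P\big(e(v)>\beta|v|\ \big|\ v\text{ is marked}\big)\le\beta .
\end{equation*}
\end{proposition}

\begin{proof}
We work in the units for which $|v|=N$, with origin at the initial point of
$X(v)$, and we condition on $v$ being marked. The parameters are chosen in the
order $\rho,N,\alpha,m_1$. Let $Y=L_m-L_m(v)$.

\textbf{Step 1} (a gap around $y$). Let $\zeta$ be the increment over $v$. The
pair $(y,\zeta)$ is independent of the position of $v$ and of the increments
outside $v$. Its density is bounded by an absolute constant and supported in
$B_1\times B_3$.

Replace the path on $v$ by a Brownian bridge of duration $1$ with increment
$\zeta$. This shortens the total time and does not change $Y$. If $\zeta$ were
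standard Gaussian and $y$ independent and uniform, we would be exactly in the
setting of Lemma \ref{lem:resample}; the random offset provides the required
law of $u$. The actual law of these data has a density bounded by an absolute
constant with respect to that one. So there is $n_0$, \emph{independent of
$\rho,N,\alpha$}, such that a) and b) of that lemma hold with probability at
least $1-\beta/3$. Let $C_1=Cn_0\ge1$ be the resulting constant in Lemma
\ref{lem:gap}.

Choose $\rho$ so small that $16\rho\le1/n_0$ and
$\epsilon:=96\rho^2n_0^2\le1/(2C_1)$. We also require that, with probability at
least $1-\beta/3$, the ball $B(y,3\rho)$ lies in a grid cube contained in
$B(y,1/n_0)$. This is possible thanks to the random shift. By b), such a cube
is pure for $v$.

\textbf{Step 2} (the two jumps). The intervals $v_1,v_2$ are dyadic, and we
apply Proposition \ref{prop:detach} at their level. The expected number of
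marked intervals $v(w)$ with $\ell(w)=j$ is $2^jp_*$, and our unit of area is
$2^{-j}/(2N)$. So the conditional mean of $e_k(v_1)+e_k(v_2)$ is at most
$CNe^{-ck}/p_*$. By (\ref{pstar}) this is at most $C$ for some
$k\le C(C_\rho N+1/\alpha)$.

For a bridge of duration $\alpha$ and increment at most $1$, the triangles
lying $\lambda$ levels below the top have mean total area at most
$C(\sqrt\alpha\,2^{-\lambda/2}+\alpha)$. So $\Sigma_k(v_1)+\Sigma_k(v_2)$ has
conditional mean at most $C(1+\alpha k)$. If $\alpha\le1/(C_\rho N)$, we
conclude that $e(v_1)+e(v_2)$ has conditional mean at most $C$.

Hence, with probability at least $1-\beta/3$, there are fillings $R_i$ of
$L_m(v_i)$ and sets $E_i$ in the territories of the $v_i$ such that
$\sum_{i=1,2}\M(R_i-T\lfloor E_i)\le C/\beta$. The cycle
$L_m(v)-\sum_{i=0}^2L_m(v_i)$ is a quadrilateral of diameter at most $3$. Let
$R_0$ be a filling of it with mass at most $9$, and put
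\begin{equation*}
T'=T-R_0-R_1-R_2,\qquad\partial T'=Y+L_m(v_0).
\end{equation*}
By subadditivity, $\M(T)\le\F(Y)+\sum_{i=0}^2\F(L_m(v_i))+9$. Passing from $T$
to $T'$ removes at least $\F(L_m(v_1))+\F(L_m(v_2))-C/\beta$ of the mass. Using
a), we obtain
\begin{equation}\label{excess}
\M(T')\le\langle Y,\bo\rangle+\F(L_m(v_0))+g,\qquad g=n_0+C/\beta .
\end{equation}

\textbf{Step 3} (little area surrounds the ball). Let $s$ be as in b), and put
$x=\|T'\|(B(y,s/2)\setminus\bar B(y,2\rho))$. The radial map about $y$ with
profile $\min\{r,(2\rho-r)_+\}$ is $1$-Lipschitz. It fixes $L_m(v_0)$ and is
constant outside $B(y,2\rho)$, in particular on $Y$. Therefore
\begin{equation*}
\F(L_m(v_0))\le\|T'\|(\bar B(y,2\rho)).
\end{equation*}
Next let $\Psi$ be the map of Lemma \ref{lem:collapse} with $a=2\rho$ and
$R=s/2$. The current $T''=\Psi_\#T'$ fills $Y$. Its mass $x'$ in $B(y,s/2)$ is
at most $(1+\epsilon)x$, and by (\ref{excess})
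\begin{equation*}
\M(T'')\le\langle Y,\bo\rangle+g+x'-x .
\end{equation*}
Lemma \ref{lem:gap} gives $x'\le C_1(g+x'-x)$. Hence
\begin{equation*}
x\le C_1g+(C_1-1)(x'-x)\le C_1g+C_1\epsilon x,
\end{equation*}
so that $x\le2C_1g$.

\textbf{Step 4} (conclusion). Choose $r\in(2\rho,3\rho)$ such that the slice of
$T'$ by $\partial B(y,r)$ has mass at most $x/\rho$. Subtracting a cone $R_3$
of mass at most $3x$ from $T'\lfloor B(y,r)$ gives a filling of $L_m(v_0)$. So
\begin{equation*}
R=R_0+R_1+R_2+T'\lfloor B(y,r)-R_3
\end{equation*}
fills $L_m(v)$. The set $E=E_1\cup E_2\cup B(y,r)$ lies in the territory of
$v$, and
\begin{equation*}
R-T\lfloor E=\big(R_0+R_1+R_2-T\lfloor(E_1\cup E_2)\big)\lfloor B(y,r)^c-R_3 .
\end{equation*}
Thus $e(v)\le C/\beta+6C_1g$ with probability at least $1-\beta$. This bound
does not depend on $N$. Choose $N$ so that it is at most $\beta N$, then
$\alpha$ as in Step 2, and finally $m_1=n_0+\log_2(2N/\alpha)$.
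\end{proof}

\subsection{Convergence}

We come to the main result.

\begin{theorem}\label{th:renorm}
Let $d=3$. There is a random variable $\cA$, measurable with respect to $X$ and
not almost surely constant, such that
\begin{equation*}
A_m-\kappa_3m\longrightarrow\cA\qquad\text{in }L^p\text{ for every }p<\infty .
\end{equation*}
\end{theorem}

\begin{proof}
Fix a small $\beta>0$, and choose the marks as in Proposition \ref{prop:mark}.

\textbf{Step 1} (most times are marked at some level). Let $t$ be uniform in
$[0,1]$. Let $\chi_j$ be the indicator that $t$ lies in a marked interval
$v(w)$ with $\ell(w)=j$. Then $E\chi_j=p_*/2$, and by scaling
$E\chi_j\chi_{j+H}$ does not depend on $j$. It tends to $p_*^2/4$ as
$H\to\infty$. Indeed, let $w'$ be the interval of level $H$ containing $t$. By
martingale convergence, $\chi_0$ is close in $L^1$ to its conditional mean
given $w'$, the increments outside $w'$, and the offset and coin of level $0$.
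Given these data, $\chi_H$ has mean $p_*/2$.

Fix $H$ such that $2^H\ge2N$ and $E\chi_0\chi_{H'}\le(1+\beta)p_*^2/4$ for all
$H'\ge H$. Then fix $G$ such that $Gp_*/2\in[\beta^{-1/2},2\beta^{-1/2}]$. By
Chebyshev's inequality, for every $n\ge0$,
\begin{equation}\label{cover}
P(\chi_{n+gH}=0\text{ for all }0\le g<G)\le\sqrt\beta+\beta .
\end{equation}

\textbf{Step 2} (small and large scales decouple). Let $m_0=GH+m_1$. For
$n\ge0$ and $m,m'\ge n+m_0$ put
\begin{equation*}
\mathcal D=A_m-A_{m'}-\sum_{\ell(u)=n}\big(\F(L_m(u))-\F(L_{m'}(u))\big).
\end{equation*}
We claim that $E|\mathcal D|\le\beta'$, where $\beta'$ depends only on $\beta$
and tends to $0$ with it.

An interval contained in some $u$ of level $n$ has four detachment costs, with
respect to minimizers of $L_m$, $L_{m'}$, $L_m(u)$ and $L_{m'}(u)$. The last
two are defined through the rescaled Brownian motion on $u$, with a grid of its
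own. Consider the marked intervals $v(w)$ with $\ell(w)=n+gH$, $0\le g<G$,
whose four costs are all at most $\beta|v|$. Any two of them are nested or
non-overlapping. Let $\mathcal G$ be the family of the maximal ones, and let
$\mathcal U$ be the family of dyadic intervals of level $n+GH$ that they do not
cover. By (\ref{cover}) and Proposition \ref{prop:mark}, the total length $W$
of $\mathcal U$ satisfies
\begin{equation*}
EW\le\sqrt\beta+\beta+4\beta\,Gp_*/2\le10\sqrt\beta .
\end{equation*}

The family $\mathcal V=\mathcal G\cup\mathcal U$ is a partition of $[0,1]$, and
the polygon $L_m-\sum_{I\in\mathcal V}L_m(I)$ is the same for $m$ and $m'$. So
by (\ref{split}), $A_m-A_{m'}$ differs from
\begin{equation*}
\sum_{I\in\mathcal V}\big(\F(L_m(I))-\F(L_{m'}(I))\big)
\end{equation*}
by at most twice the sum of the first two costs. The same argument in each $u$
compares the sum over $u$ in $\mathcal D$ with the same expression. Hence
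$|\mathcal D|$ is at most twice the sum of the four costs over $\mathcal V$.

The costs of $\mathcal G$ add up to at most $4\beta$. For $\mathcal U$ we use
Proposition \ref{prop:detach}. By the Schwarz inequality,
$E\sum_{I\in\mathcal U}\Sigma_k(I)\le Ck(EW)^{1/2}$. Therefore
\begin{equation*}
E|\mathcal D|\le8\beta+Ck\beta^{1/4}+Ce^{-ck},
\end{equation*}
and the choice $k=\lceil\log(1/\beta)\rceil$ proves the claim.

\textbf{Step 3} (convergence of the means). The sequence $b_m=a_m-\kappa m$ is
bounded, by Theorem \ref{th:bounded}. Taking expectations in Step 2, we get
\begin{equation*}
|(b_{m+n}-b_{m'+n})-(b_m-b_{m'})|\le\beta'
\qquad\text{for all }m>m'\ge m_0,\ n\ge0 .
\end{equation*}
Sum over $n=q(m-m')$, $0\le q<M$. The first differences telescope, so
\begin{equation*}
M|b_m-b_{m'}|\le M\beta'+2\sup_l|b_l| .
\end{equation*}
Letting $M\to\infty$ gives $|b_m-b_{m'}|\le\beta'$. Thus $(b_m)$ converges.

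\textbf{Step 4} (conclusion). The sum over $u$ in $\mathcal D$ has $2^n$
independent terms. By Theorem \ref{th:bounded} its variance is at most
$C2^{-n}$. So for $m,m'\ge n+m_0$,
\begin{equation*}
E|(A_m-a_m)-(A_{m'}-a_{m'})|\le2\beta'+C2^{-n/2}.
\end{equation*}
Hence $A_m-\kappa m$ converges in $L^1$. Being bounded in every $L^p$, it
converges in every $L^p$.

Finally, let $\cA^\pm$ be the corresponding limits for the two rescaled halves
of the path. Subadditivity gives
\begin{equation*}
\cA\le\M(\Delta_{[0,1]})-\kappa+\tfrac12(\cA^-+\cA^+).
\end{equation*}
If $\cA$ were constant, we would have $\M(\Delta_{[0,1]})\ge\kappa>0$ almost
surely, which is false.
\end{proof}

\subsection{Remarks on what is left open}

For $d\ge4$ we have obtained the surface and the bounded remainder, but not the
convergence of the remainder. Dimension three entered through the duality with
calibrations and through Lemma \ref{lem:gap}. Both rely on the decomposition of
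a current of codimension one into boundaries of sets.

Theorem \ref{th:plateau} gives convergence of the minimizers only along
subsequences, and we do not know whether the limit is almost surely unique. We
have worked only with dyadic polygons; another approximation scheme may be
expected to change $\cA$ by a deterministic constant, but we have not proved
this. The value of $\kappa_d$ is unknown.

\end{document}
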